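\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\mathrm d}
\newcommand{\oB}{\overline B}

\begin{document}
\title{Continuous solutions of nonlinear semialgebraic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\R^n$ and $Z\subset X\times\R^D$ be semialgebraic sets, and suppose that $Z$ contains the graph of a continuous function on $X$. We prove that $Z$ contains the graph of a continuous semialgebraic function on $X$, and that the first function can be deformed to the second within $Z$. No linearity, convexity or closedness is assumed. The proof, which resembles the slice-by-slice selection used by Bierstone and Campesato for linear equations on curves, works by means of a homotopy lifting theorem for families of solutions. It follows also that continuous solvability is a semialgebraic condition on parameters. When $\dim X=1$, we prove the analogous existence theorem for $\cC^m$ solutions. Everything remains valid in any o-minimal expansion of the real field.
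\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
The subject of this paper is a system of conditions
\begin{equation}\label{eq:system}
(x,f(x))\in Z,\qquad x\in X,
\end{equation}
on an unknown function $f:X\to\R^D$, where $X\subset\R^n$ and $Z\subset X\times\R^D$ are semialgebraic. Any system of polynomial equations and inequalities in $f(x)$, with coefficients that are semialgebraic functions of $x$, has this form. In other language, $f$ is a selection of the set-valued mapping $x\mapsto Z_x$, or a section of the projection $Z\to X$.

If \eqref{eq:system} has a continuous solution, does it have one that is continuous and semialgebraic? We show that it always does; see Theorem \ref{thm:main}, and Corollary \ref{cor:rel} for a version with interpolation and approximation. We also show that, in a semialgebraic family of systems, the members having a continuous solution form a semialgebraic set (Corollary \ref{cor:param}).

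For linear equations with polynomial coefficients, the question was answered by Fefferman and Koll\'ar \cite{FK}. Aschenbrenner and Thamrongthanyalak \cite{AT} treated definable linear systems using an o-minimal version of Michael's selection theorem for convex fibres, and Czapla and Paw{\l}ucki \cite{CP} gave a version of that theorem for fibres that are Lipschitz cells. The question for general $Z$ was taken up by Sokantika and Thamrongthanyalak \cite{ST}. They settled it when the connected components of every $Z_x$ are convex, when $n=1$, and when $D=1$. To our knowledge, it has remained open for all $n,D\geq2$. The statement that every solution can be \emph{deformed} to a semialgebraic one was known for a product $Z=X\times Y$, by the comparison theorem of Delfs and Knebusch \cite{DK} (see \cite{BO} for the o-minimal case).

A related argument appears in the work of Bierstone and Campesato \cite{BC} on $\cC^m$ solutions of linear equations on a curve, which builds on that of Fefferman and Luli \cite{FL} in the plane. Near a singular point, they cut the curve into transverse slices and discard the regularity of the given solution in the radial variable. They keep only first-order conditions on each slice: the equations, and the smallness of certain errors. A semialgebraic solution is then selected along a path on which the errors tend to zero. Our proof resembles this scheme, with two main differences. When $\dim X>1$, the solutions on a slice no longer form a semialgebraic set, so curve selection has to be replaced by a homotopy lifting theorem (Theorem \ref{thm:lift}). Secondly, solutions of nonlinear equations cannot be combined by a partition of unity, and we use an ordered covering by cubes instead.

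On a curve, the scheme of \cite{BC} also gives $\cC^m$ solutions of nonlinear systems (Theorem \ref{thm:curve}). We do not treat nonlinear systems with both $m\geq1$ and $\dim X\geq2$.

The text is written in semialgebraic terms. Section \ref{sec:omin} explains why the proofs apply in every o-minimal expansion of the real field, which is the setting of \cite{ST}.

\subsection{Notation}
All sets are subsets of Euclidean spaces, which carry the maximum norm $|\cdot|$. The open cube with centre $a$ and radius $r$ is $B(a,r)$; its closure is $\oB(a,r)$ and its boundary is $S(a,r)$. The distance from $p$ to $A$ is $\dist(p,A)$. We put $\dist(p,\emptyset):=1$, $\dim\emptyset:=-1$ and $I:=[0,1]$. If $X\subset T\times\R^n$, then $X_t$ is the fibre over $t\in T$. A \emph{partition} always means a partition into finitely many semialgebraic sets, called its \emph{pieces}. A \emph{polyhedron} is a union of some of the open simplices of a finite simplicial complex; it need not be closed.

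\subsection{Recall on Hardt's triviality theorem}\label{subsec:hardt}
We use the elementary theory of semialgebraic sets freely (cell decomposition, monotonicity, dimension and semialgebraic choice; see \cite{vdD}). We also need Hardt's theorem \cite{H} combined with triangulation of the fibre \cite[Chapters 8, 9]{vdD}, in the following form.

\smallskip
\emph{Let $X\subset T\times\R^n$ and $X_1,\dots,X_k\subset X$ be semialgebraic. There is a partition of $T$ such that, for each piece $T'$, there are a polyhedron $L\subset\R^n$ and a semialgebraic homeomorphism $\theta:T'\times L\to X|_{T'}$ commuting with the projections to $T'$, for which each $X_i|_{T'}$ is a union of sets $\theta(T'\times\sigma)$, with $\sigma$ an open simplex of $L$.}

\subsection{Semialgebraic systems and main results}
By a \emph{solution} of \eqref{eq:system} we always mean a continuous one. A \emph{straightening} of a solution $f$ is a continuous mapping $F:X\times I\to\R^D$ such that every $F(\cdot,\tau)$ is a solution, $F(\cdot,0)=f$, and $F(\cdot,1)$ is semialgebraic.

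\begin{theorem}\label{thm:main}
Let $X\subset\R^n$ and $Z\subset X\times\R^D$ be arbitrary semialgebraic sets. Every solution of \eqref{eq:system} has a straightening. In particular, if \eqref{eq:system} has a continuous solution, then it has a continuous semialgebraic solution.
\end{theorem}

In the linear case, one can shrink the fibres $Z_x$ until they depend lower semicontinuously on $x$, and then apply Michael's theorem. This does not work in general.

\begin{example}
Let $X=\mathbb C$ and $Z=\{(x,y)\in\mathbb C^2: y^2=x\}$. The fibres are nonempty and compact, and they vary continuously in the Hausdorff metric. But there is no solution on any neighbourhood of $0$.
\end{example}

The proof of Theorem \ref{thm:main} therefore has to retain homotopical information from the given solution. We do this by working with families.

\begin{definitions}
A \emph{family} $(T,X,Z)$ consists of semialgebraic sets $T$, $X\subset T\times\R^n$ and $Z\subset X\times\R^D$. The $X_t$ are its \emph{fibres}. For a continuous mapping $h:K\to T$, put
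\[
h^*X:=\{(k,x): k\in K,\ x\in X_{h(k)}\}.
\]
A \emph{solution} on a subset $N\subset h^*X$ is a continuous mapping $g:N\to\R^D$ such that $(h(k),x,g(k,x))\in Z$ for all $(k,x)\in N$. If $N=h^*X$, we call $g$ a solution \emph{over $h$}, or \emph{over $K$} when $h$ is understood.

We say that \emph{solutions lift} over $T'\subset T$ if the following holds. For every set $K$ and every continuous $h:K\times I\to T'$, each solution $g_0$ over $K\times\{0\}$ extends to a solution $g$ over $K\times I$; moreover, $g$ can be taken semialgebraic if $K$, $h$ and $g_0$ are semialgebraic.
\end{definitions}

\begin{theorem}\label{thm:lift}
For every family $(T,X,Z)$, there is a partition of $T$ such that solutions lift over each piece.
\end{theorem}

The point is that one partition serves for all solutions, whatever their complexity. It cannot be obtained by trivializing the mappings $Z_t\to X_t$, since a family of polynomial mappings may contain infinitely many topological types \cite{T}.

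\begin{corollary}\label{cor:param}
Let $(T,X,Z)$ be a family, and let $T_0$ be the set of $t\in T$ for which the system defined by $Z_t$ has a continuous solution on $X_t$. Then $T_0$ is semialgebraic. It has a partition over each piece of which there is a semialgebraic solution, jointly continuous in $(t,x)$.
\end{corollary}

\begin{proof}
Refine the partition of Theorem \ref{thm:lift} so that its pieces are cells. Suppose that a piece $T'$ contains a point $t_0\in T_0$. By Theorem \ref{thm:main}, there is a semialgebraic solution $f$ on $X_{t_0}$. Choose a semialgebraic homotopy $h:T'\times I\to T'$ from the constant mapping $t_0$ to the identity. Extend $g_0(t,x):=f(x)$ to a semialgebraic solution over $h$, and restrict to $T'\times\{1\}$. This gives a solution over $T'$, so $T'\subset T_0$.
\end{proof}

\begin{remarks}
(1) Corollary \ref{cor:param} cannot be made effective. Let $Y$ be a compact polyhedron whose fundamental group has unsolvable word problem (Novikov--Boone), and let $\gamma:\partial I^2\to Y$ be a piecewise linear edge loop. Put $X:=I^2$, with $Z_x:=\{\gamma(x)\}$ on the boundary and $Z_x:=Y$ in the interior. There is a solution if and only if $\gamma$ is null-homotopic, and no algorithm decides this.

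(2) If $f$ is a homeomorphism onto a semialgebraic set, we cannot ask that the semialgebraic solution be a homeomorphism onto the same set. Indeed, there are homeomorphic compact polyhedra that are not semialgebraically homeomorphic \cite{M,SY}.
\end{remarks}

The next statement is a global analogue, for continuous functions, of Artin's approximation theorem \cite{A}. It is proved in Section \ref{sec:rel}. Let $\cC(X)$ be the ring of continuous real functions on a semialgebraic set $X$, and $\mathcal S(X)$ the subring of semialgebraic ones.

\begin{corollary}\label{cor:ec}
The ring $\mathcal S(X)$ is existentially closed in $\cC(X)$. That is, if $p_i,q_j\in\mathcal S(X)[y_1,\dots,y_D]$ are finitely many polynomials, and the conditions $p_i=0$, $q_j\neq0$ can be satisfied in the ring $\cC(X)$, then they can be satisfied in $\mathcal S(X)$.
\end{corollary}

Finally, we have a $\cC^m$ result on curves. It was proved for linear equations in \cite[Corollary 1.6]{BC}, and by Jiang and Luli \cite{JL} for linear inequalities on $\R$ with Nash right-hand side.

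\begin{theorem}\label{thm:curve}
Let $\dim X\leq1$ and $m\geq1$. If \eqref{eq:system} is satisfied by some $f\in\cC^m(\R^n,\R^D)$, then it is satisfied by a semialgebraic $g\in\cC^m(\R^n,\R^D)$.
\end{theorem}

\section{Proof of the main theorem}\label{sec:main}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:lift}, whose proof in Section \ref{sec:lift} is independent.

Fix a solution $f$ of \eqref{eq:system} and a point $a\in X$. For small $r$, the slice $X\cap S(a,r)$ has smaller dimension than $X$. By induction, it carries a semialgebraic solution with values near $f(a)$. The difficulty is that the complexity of these solutions could grow without bound as $r\to0$. We therefore use the induction on one slice only, and transport the resulting solution towards $a$. As in \cite[Proposition 2.3]{BC}, the limit condition at $a$ is replaced by a first-order condition on each slice, here $|y-f(a)|\leq\ep$, and we move along a semialgebraic path on which $\ep$ and $r$ both tend to zero.

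\begin{lemma}\label{lem:halfline}
If solutions lift over $T'$, then the same extension property, including its semialgebraic part, holds with $[0,\infty)$ in place of $I$.
\end{lemma}

\begin{proof}
Let $h:K\times[0,\infty)\to T'$, and let $g_0$ be a solution over $K\times\{0\}$. Define $h':(K\times[0,\infty))\times I\to T'$ by
\[
h'(k,s,\tau):=h\bigl(k,\min\{s,\tau(1+s)\}\bigr).
\]
There is a solution $g'$ over $h'$ with $g'(k,s,0,x)=g_0(k,x)$. Take $g(k,s,x):=g'(k,s,s/(1+s),x)$.
\end{proof}

For $a\in\overline X$ and $\ep>0$, put
\[
V(a,\ep):=\begin{cases}\oB(f(a),\ep),& a\in X,\\ \R^D,& a\in\overline X\setminus X.\end{cases}
\]

\begin{proposition}\label{prop:cone}
Let $a\in\overline X$. There is $\ep(a)>0$, and for each $\ep\in(0,\ep(a))$ there is $r(a,\ep)>0$, such that the following hold for $0<r<r(a,\ep)$.
\begin{enumerate}
\item $f(X\cap\oB(a,r))\subset V(a,\ep/4)$.
\item Every straightening of $f|_{X\cap S(a,r)}$ with values in $V(a,\ep)$ extends to a straightening of $f|_{X\cap\oB(a,r)}$ with values in $V(a,\ep)$.
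\end{enumerate}
\end{proposition}

\begin{proof}
We may take $a=0$. Consider the family with parameters $(\ep,r)\in(0,\infty)^2$, fibres $X\cap S(0,r)$, and conditions $y\in Z_x\cap V(a,\ep)$. By Theorem \ref{thm:lift} and cell decomposition, its solutions lift over a set
\[
\Lambda=\{(\ep,r): 0<\ep<\ep(a),\ 0<r<\beta(\ep)\},
\]
where $\beta$ is positive, continuous and semialgebraic. Replacing $\beta(\ep)$ by $\min\{\beta(\ep),\ep\}$ and decreasing $\ep(a)$, we arrange that $\beta$ is strictly increasing with $\beta(0+)=0$. Choose $r(a,\ep)\leq\beta(\ep)$ so that (1) holds.

Fix $\ep$, $r$ and a straightening $F$ as in (2). For $0<s\leq r$, put $\eta_1(s):=\beta^{-1}(s\beta(\ep)/r)$. Then $\eta_1(r)=\ep$ and $\eta_1(0+)=0$. Since $r<\beta(\ep)$, we have $(e,s)\in\Lambda$ whenever $\eta_1(s)\leq e\leq\ep$. Apply Lemma \ref{lem:halfline} to the semialgebraic path $s\mapsto(\eta_1(s),s)$, starting from $F(\cdot,1)$ at $s=r$. We obtain a semialgebraic solution $g$ of \eqref{eq:system} on $X\cap\{0<|x|\leq r\}$ that extends $F(\cdot,1)$ and satisfies $g(x)\in V(a,\eta_1(|x|))$.

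It remains to join $f$ to $g$. By (1) and the continuity of $f$, there is a continuous function $\eta$ on $(0,r]$ such that $\eta_1\leq\eta\leq\ep$, $\eta(0+)=0$ and $f(x)\in V(a,\eta(|x|))$ for $x\in X$, $0<|x|\leq r$. Define
\[
h:(0,r]\times I\to\Lambda,\qquad h(s,\tau):=(\eta(s),s).
\]
The mappings $f$, $F$ and $g$ together give a solution over the union of the three sides $\tau=0$, $s=r$ and $\tau=1$. There is a homeomorphism of $(0,r]\times I$ onto $\R\times[0,\infty)$ taking this union to $\R\times\{0\}$. By Lemma \ref{lem:halfline}, the solution extends over $(0,r]\times I$. Thus $F$ extends to a homotopy of solutions from $f$ to $g$ on $X\cap\{0<|x|\leq r\}$, with $F(x,\tau)\in V(a,\eta(|x|))$. If $a\notin X$, we are done. If $a\in X$, set $F(a,\tau):=f(a)$; the extension is continuous because $\eta(0+)=0$.
\end{proof}

We will apply Proposition \ref{prop:cone} to finitely many cubes in turn. To control their overlaps, we use an elementary case of Besicovitch's covering theorem, whose proof we recall.

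\begin{lemma}\label{lem:cover}
Let $E\subset\R^n$ be compact, and let $r:E\to\{1,\frac12,\frac14,\dots\}$ be any function. Then $E$ is covered by finitely many cubes $B_j=B(a_j,r(a_j))$, $a_j\in E$, which can be given colours $c(j)\in\{1,\dots,6^n\}$ so that distinct cubes of the same colour have disjoint closures.
\end{lemma}

\begin{proof}
Choose $a_j$ successively as a point of $E_j:=E\setminus(B_1\cup\dots\cup B_{j-1})$ at which $r$ is largest, and put $r_j:=r(a_j)$. For $i<j$, we have $|a_i-a_j|\geq r_i\geq r_j$. If the process did not stop, then $r_j\to0$, and a common point $a$ of the nested compact sets $E_j$ would satisfy $r(a)\leq r_j$ for all $j$, which is absurd.

Suppose that $p\in\oB_i\cap\oB_j$, where $i<j$. The vectors $a_i-p$ and $a_j-p$ cannot have the same sequence of coordinate signs in $\{-,0,+\}^n$, for then $|a_i-a_j|<r_i$. So a point lies in at most $3^n$ of the closed cubes. If $i<j$ and $\oB_i$ meets $\oB_j$, then $\oB_i$ contains one of the $2^n$ vertices of $\oB_j$. Hence $\oB_j$ meets fewer than $6^n$ earlier closed cubes, and the colours can be assigned successively.
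\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $d:=\dim X$, the case $d=-1$ being trivial. After a semialgebraic homeomorphism of $\R^n$ onto an open cube, we may assume that $\overline X$ is compact.

Let $N:=6^n$. For each $a\in\overline X$, choose an integer $k(a)$ with $4^{-Nk(a)}<\ep(a)$. Then choose $r(a)\in\{1,\frac12,\frac14,\dots\}$ such that
\[
r(a)<r\bigl(a,4^{-Nk(a)-c}\bigr)\quad(c=1,\dots,N),\qquad \dim\bigl(X\cap S(a,r(a))\bigr)<d.
\]
The last condition excludes only finitely many radii. Lemma \ref{lem:cover} gives a covering of $\overline X$ by cubes $B_1,\dots,B_q$. Put
\[
\ep_j:=4^{-Nk(a_j)-c(j)},\qquad V_j:=V(a_j,\ep_j).
\]
Renumber the cubes so that those with centre in $X$ come first, in nondecreasing order of $\ep_j$. We claim that
\begin{equation}\label{eq:nested}
V_i\subset V_j\qquad\text{if } i<j\text{ and } X\cap\oB_i\cap\oB_j\neq\emptyset.
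\end{equation}
This is clear if $a_j\notin X$. Otherwise, both centres lie in $X$. Since $c(i)\neq c(j)$, the numbers $\ep_i$ and $\ep_j$ are different powers of $4$, so $\ep_i\leq\ep_j/4$. Take $x\in X\cap\oB_i\cap\oB_j$ and $y\in V_i$. By Proposition \ref{prop:cone}(1),
\[
|y-f(a_j)|\leq|y-f(a_i)|+|f(a_i)-f(x)|+|f(x)-f(a_j)|\leq\ep_i+\frac{\ep_i}4+\frac{\ep_j}4<\ep_j.
\]
This proves \eqref{eq:nested}.

Let $Y_0:=X\cap\bigcup_j\partial B_j$, and $Y_j:=Y_{j-1}\cup(X\cap\oB_j)$ for $j\geq1$. We construct straightenings $F_j$ of $f|_{Y_j}$, $j=0,\dots,q$, such that
\begin{equation}\label{eq:invariant}
F_j(x,\tau)\in V_l\qquad\text{whenever } l>j\text{ and } x\in Y_j\cap\oB_l.
\end{equation}
For $j=0$, the conditions \eqref{eq:invariant} are semialgebraic, and $f|_{Y_0}$ satisfies them. We add them to the system on $Y_0$. Since $\dim Y_0<d$, the inductive hypothesis provides $F_0$.

Suppose that $F_{j-1}$ is given. Its restriction to $X\cap\partial B_j$ has values in $V_j$. By Proposition \ref{prop:cone}(2), this restriction extends to a straightening on $X\cap\oB_j$ with values in $V_j$. Define $F_j$ to be this extension on $X\cap\oB_j$, discarding any earlier values inside $B_j$, and to be $F_{j-1}$ on $Y_{j-1}\setminus B_j$. These two sets are closed in $Y_j$, and the definitions agree on their intersection $X\cap\partial B_j$. So $F_j$ is a straightening, and \eqref{eq:invariant} holds by \eqref{eq:nested}. Since $Y_q=X$, the theorem follows.
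\end{proof}

\section{Lifting solutions in families}\label{sec:lift}

In this section, sets and mappings are constructed by first-order formulas or by appeal to an inductive hypothesis. They are therefore semialgebraic whenever the data are. This applies to all the statements below, so we prove the two parts of the lifting property simultaneously, without further comment.

We first reduce Theorem \ref{thm:lift} to a statement about germs on the normal slices of a stratum. The passage to normal slices is modelled on \cite[Lemma 5.1]{FL} (compare \cite[Lemma 2.1]{BC}), and the induction over skeleta is of the kind familiar from the theory of flexible sheaves \cite{G}. We then lift germs by lifting solutions on small spheres, whose dimension is lower. We begin with two elementary lemmas.

\begin{lemma}\label{lem:majorant}
Let $A$ be a nonempty closed subset of $M$. Let $u:M\setminus A\to[0,\infty]$ be a function, not necessarily continuous, which tends to $0$ at every point of $A$. Then there are an open neighbourhood $M'$ of $A$ in $M$ and a continuous function $\ep$ on $M'$ such that $\ep=0$ on $A$ and $\ep>u$ on $M'\setminus A$.
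\end{lemma}

\begin{proof}
Let $M'$ be the interior of $A\cup\{u\leq1\}$ in $M$. For $p\in M'\setminus A$, put
\[
\ep(p):=\dist(p,A)+\sup_{q\in M'\setminus A}u(q)\max\Bigl\{0,\,1-\frac{|p-q|}{\dist(p,A)}\Bigr\}.
\]
The functions of $p$ under the supremum are locally Lipschitz, uniformly in $q$, so $\ep$ is continuous off $A$. Taking $q=p$ gives $\ep>u$. Only points $q$ with $|p-q|<\dist(p,A)$ contribute, so $\ep$ tends to $0$ at every point of $A$.
\end{proof}

\begin{lemma}\label{lem:patch}
Let $A\subset M$, and let $A_1,\dots,A_q$ be open subsets of $A$ that cover $A$. Let $g_i$ be a continuous mapping on a neighbourhood of $A_i$ in $M$, and suppose that $g_i=g_j$ near each point of $A_i\cap A_j$. Then there is a continuous mapping $g$ on an open neighbourhood of $A$ in $M$ such that $g=g_i$ near each point of $A_i$, and every value $g(p)$ is one of the values $g_i(p)$.
\end{lemma}

\begin{proof}
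Put $\lambda_i:=\dist(\cdot,A\setminus A_i)$ and $E_i:=\{p\in M:\lambda_i(p)=\max_j\lambda_j(p)\}$. The $E_i$ form a closed covering of $M$, and $E_i\cap A\subset A_i$. Let $N$ be the interior of the set of $p\in M$ at which all the $g_i$ with $p\in E_i$ are defined and agree. A point of $A$ has a neighbourhood meeting only those $E_i$ that contain it, so $A\subset N$. Take $g:=g_i$ on $N\cap E_i$.
\end{proof}

Suppose that $(T,X,Z)$ is a family with $0\in X_t$ for all $t$. A \emph{germ} over $h:K\to T$ is a solution on a neighbourhood of $K\times\{0\}$ in $h^*X$; two are identified if they agree on a smaller neighbourhood. We define the phrase \emph{germs lift over $T'$} just as for solutions.

Germs, like solutions, can be pulled back by continuous mappings $K'\to K$. They can be glued over finite open coverings of $K$, by Lemma \ref{lem:patch}. They can also be glued over finite closed coverings. For this, choose relatively open sets on which representatives are defined and agree, and remove from $h^*X$ their relative complements, which are closed and miss $K\times\{0\}$.

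\begin{lemma}\label{lem:relative}
Suppose that solutions lift over $T'$, and let $h:K\times I\to T'$ be continuous. Let $C\subset O\subset K$, with $C$ closed and $O$ open in $K$. Let $g_0$ and $g_1$ be solutions over $K\times\{0\}$ and $O\times I$, respectively, which agree over $O\times\{0\}$. Then there is a solution over $K\times I$ equal to $g_0$ over $K\times\{0\}$ and to $g_1$ over $C\times I$. The same holds with germs in place of solutions.
\end{lemma}

\begin{proof}
Using distance functions, choose a continuous $\chi:K\to I$ with $\chi=1$ on $C$ and $\operatorname{supp}\chi\subset O$. Gluing over the closed sets $K\times\{0\}$ and $\operatorname{supp}\chi\times I$, and restricting, we obtain $g$ over $\{\tau\leq\chi(k)\}$. Lift the homotopy $(k,\tau)\mapsto h(k,\min\{1,\chi(k)+\tau\})$, starting from $g(k,\chi(k),x)$, to obtain $g'$. For $\tau\geq\chi(k)$, set $g(k,\tau,x):=g'(k,\tau-\chi(k),x)$.
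\end{proof}

\begin{proposition}\label{prop:germs}
Let $d\geq0$, and assume that Theorem \ref{thm:lift} holds for all families whose fibres have dimension $<d$. Let $(T,X,Z)$ be a family such that $0\in X_t$ and $\dim X_t\leq d$ for all $t$. Then there is a partition of $T$ such that germs lift over each piece.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lift}, assuming Proposition \ref{prop:germs}]
We use induction on the largest dimension $d$ of a fibre. The case $d=-1$ is trivial, so the hypothesis of the proposition is available. The theorem is the case $A=X$ of the following claim.

\begin{claim}\label{claim:skeleton}
Let $(T,X,Z)$ be a family with fibres of dimension $\leq d$, and let $A\subset X$ be semialgebraic. There is a partition of $T$ with the following property. If $h:K\times I\to T$ has values in one piece, and $g_0$ is a solution over $K\times\{0\}$, then there is a solution on an open neighbourhood of $h^*A$ in $h^*X$ which agrees with $g_0$ wherever both are defined.
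\end{claim}

We prove the claim by induction on a bound $e$ for $\dim A_t$, the case $e=-1$ being trivial. We are free to replace $T$ by the pieces of a partition, and to change $X$ by a semialgebraic homeomorphism over $T$. By \S\ref{subsec:hardt}, we may thus assume that $X=T\times L$ and $A=T\times L_A$, where $L\subset\R^n$ is a polyhedron and $L_A$ is a union of open simplices of $L$.

Let $\sigma\subset L_A$ be an open $e$-simplex, and let $\sigma^\perp$ be the orthogonal complement of its direction. The \emph{normal family} of $\sigma$ has parameters $(t,u)\in T\times\sigma$, fibres $\{v\in\sigma^\perp:u+v\in L\}$, and conditions $(t,u+v,y)\in Z$. By Proposition \ref{prop:germs}, $T\times\sigma$ has a partition over whose pieces the germs of this family lift. Call these pieces, for all such $\sigma$, the \emph{good sets}.

Now apply \S\ref{subsec:hardt} to $A$ and the good sets. After partitioning $T$, we obtain a polyhedron $L'$ of dimension $\leq e$ and a homeomorphism $\psi:T\times L'\to A$ over $T$. The complement of the good sets in $A$ has fibres of dimension $<e$. Hence, for each open $e$-simplex $\sigma'$ of $L'$, the set $\psi(T\times\sigma')$ lies in one good set. Let $L''$ be the union of the open simplices of $L'$ of dimension $<e$; it is closed in $L'$. Partition $T$ once more, using the claim for $A':=\psi(T\times L'')$.

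Let $h$ and $g_0$ be given. We have a solution $g_1$ on an open neighbourhood $N_1$ of $h^*A'$ which agrees with $g_0$. Identify $h^*A$ with $K\times L'\times I$ by means of $\psi$. Since $I$ is compact,
\[
O:=\{(k,\ell)\in K\times L':\{(k,\ell)\}\times I\subset N_1\}
\]
is an open neighbourhood of the closed set $K\times L''$. Choose a closed neighbourhood $C$ of $K\times L''$ in $K\times L'$ with $C\subset O$.

Fix an open $e$-simplex $\sigma'$ of $L'$, with $\psi(T\times\sigma')\subset T\times\sigma$, say. Define
\[
H:K\times\sigma'\times I\to T\times\sigma,\qquad H(k,\ell,\tau):=\psi(h(k,\tau),\ell)=:(h(k,\tau),u(k,\ell,\tau)).
\]
The set $\psi(T\times\sigma')$ is open in $A$, hence in $T\times\sigma$. Therefore
\[
(k,\ell,\tau,v)\mapsto(k,\tau,u(k,\ell,\tau)+v)
\]
is a homeomorphism of the pull-back by $H$ of the normal family onto an open subset of $h^*X$. It identifies germs of the normal family over $H$ with solutions near $K\times\sigma'\times I$ in $h^*X$.

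In this way, $g_0$ gives a germ over $K\times\sigma'\times\{0\}$, and $g_1$ gives a germ over $(O\cap(K\times\sigma'))\times I$. Since $H$ has values in a good set, Lemma \ref{lem:relative} yields a solution $g_{\sigma'}$ on a neighbourhood of $K\times\sigma'\times I$ in $h^*X$. It agrees with $g_1$ near each point of $(\operatorname{int}C\cap(K\times\sigma'))\times I$ and, after shrinking its domain, with $g_0$ wherever both are defined.

The sets $K\times\sigma'\times I$ are pairwise disjoint, and together with $\operatorname{int}C\times I$ they form an open covering of $h^*A$. Lemma \ref{lem:patch}, applied to the $g_{\sigma'}$ and $g_1$, proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:germs}]
Let $W:=\{(t,y):(t,0,y)\in Z\}$ be the set of possible values at the origin. The \emph{link family} has parameter set
\[
\Lambda:=\{(t,y,\ep,r)\in W\times(0,\infty)^2:\dim(X_t\cap S(0,r))<d\}.
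\]
Its fibres are the sets $X_t\cap S(0,r)$, and its conditions on a value $z\in\R^D$ are
\[
(t,x,z)\in Z,\qquad |z-y|\leq\ep.
\]
By hypothesis, solutions of the link family lift over the pieces of some partition of $\Lambda$. For each $t$, the definition of $\Lambda$ excludes only finitely many $r$. Take a cell decomposition compatible with $W\times(0,\infty)^2$ and with these pieces, the last two variables being $\ep$ and $r$, in that order. The cells adjacent to $\ep=0$ and $r=0$ give a partition $\{W_i\}$ of $W$ and positive continuous semialgebraic functions $\alpha_i$, $\beta_i$, such that solutions of the link family lift over each set
\[
\Lambda_i:=\{(w,\ep,r):w\in W_i,\ 0<\ep<\alpha_i(w),\ 0<r<\beta_i(w,\ep)\}\subset\Lambda.
\]

By \S\ref{subsec:hardt}, after partitioning $T$, we have a polyhedron $P$ and a semialgebraic homeomorphism
\[
T\times P\to W,\qquad(t,\xi)\mapsto(t,c(t,\xi)),
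\]
which takes $T\times\sigma$ into one of the $W_i$, for each open simplex $\sigma$ of $P$. We show that germs lift over $T$, with no further partition.

Let $h:K\times I\to T$, and let $g_0$ be a germ over $K\times\{0\}$; we fix a representative $g_0(k,x)$. Define a continuous mapping $\varphi:K\to P$ by $g_0(k,0)=c(h(k,0),\varphi(k))$, and put
\[
y(k,\tau):=c(h(k,\tau),\varphi(k)).
\]

\begin{claim}\label{claim:germ}
$g_0$ extends to a germ $g$ over $K\times I$ such that $g(k,\tau,0)=y(k,\tau)$.
\end{claim}

We use induction on the number of open simplices that meet $\varphi(K)$. If there are none, $K$ is empty. Otherwise, let $\sigma$ be one of least dimension. Then $K_0:=\varphi^{-1}(\sigma)=\varphi^{-1}(\overline\sigma)$ is closed in $K$. Put $K_1:=K\setminus K_0$ and $\delta(k):=\dist(k,K_0)$. By induction, there is a germ $g_1$ over $K_1\times I$ as in the claim. Its domain may shrink as $k$ approaches $K_0$. We will keep $g_1$ for very small $|x|$ and continue it outwards, using the link family over the single set $\Lambda_i$ that corresponds to $\sigma$.

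\smallskip\noindent
(1) \emph{The inner radius.} There is a continuous function $\rho$ on $K$, zero on $K_0$ and positive on $K_1$, such that, at all points $(k,\tau,x)\in h^*X$ with $|x|<\rho(k)$, a fixed representative of $g_1$ is defined, agrees with $g_0$ if $\tau=0$, and satisfies
\begin{equation}\label{eq:inner}
|g_1(k,\tau,x)-y(k,\tau)|\leq\delta(k).
\end{equation}
Indeed, let $E$ be the set of points of $h^*X$ over $K_1\times I$ at which one of these conditions fails. No point $(k,\tau,0)$ with $k\in K_1$ is a limit of points of $E$. So we can take $\rho(k):=\min\{\delta(k),\min_{\tau\in I}\dist((k,\tau,0),E)\}$.

\smallskip\noindent
(2) \emph{The centre.} Let $\pi$ be the orthogonal projection onto the affine span of $\sigma$. Then $U:=\{k\in K:\pi\varphi(k)\in\sigma\}$ is an open neighbourhood of $K_0$. For $k\in U$, put
\[
y'(k,\tau):=c(h(k,\tau),\pi\varphi(k)),\qquad w(k,\tau):=(h(k,\tau),y'(k,\tau)).
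\]
Then $y'=y$ on $K_0\times I$, and all the points $w(k,\tau)$ lie in the same $W_i$. The function $\alpha(k):=\frac12\min_{\tau\in I}\alpha_i(w(k,\tau))$ is positive and continuous on $U$.

\smallskip\noindent
(3) \emph{The error bound.} Define three functions on $M:=U\times[0,\infty)$ by
\begin{align*}
u_1(k,r)&:=\inf\{e\in(0,\alpha(k)]: r<\beta_i(w(k,\tau),e')\text{ for all }\tau\in I,\ e'\in[e,\alpha(k)]\},\\
u_2(k,r)&:=\sup\{|g_0(k,x)-y'(k,0)|:x\in X_{h(k,0)},\ |x|=r\},\\
u_3(k,r)&:=\delta(k)+\max_{\tau\in I}|y(k,\tau)-y'(k,\tau)|.
\end{align*}
Here $\inf\emptyset=\infty$ and $\sup\emptyset=0$, and $u_2:=\infty$ if $g_0$ is undefined at one of the points in question.

Each of these functions tends to $0$ at every point $(k_0,0)$ with $k_0\in K_0$. For $u_2$ and $u_3$, this follows from continuity and the equality $y'=y$ on $K_0\times I$. For $u_1$, fix $0<e<\alpha(k_0)$. By compactness of $I\times[e,\frac32\alpha(k_0)]$, the function $\beta_i(w(k,\tau),e')$ is defined and bounded below by a positive constant for $(\tau,e')$ in this set and $k$ near $k_0$. So $u_1\leq e$ near $(k_0,0)$.

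By Lemma \ref{lem:majorant}, there is a continuous function $\ep$ on an open neighbourhood $M'$ of $K_0\times\{0\}$ in $M$, which vanishes on $K_0\times\{0\}$ and exceeds $\max\{u_1,u_2,u_3\}$ elsewhere. Shrink $M'$ so that $\ep(k,r)<\alpha(k)$, and put $M^+:=M'\cap\{r>0\}$. Since $u_1<\ep<\alpha$ on $M^+$, we obtain a continuous mapping
\[
H:M^+\times I\to\Lambda_i,\qquad H(k,r,\tau):=(w(k,\tau),\ep(k,r),r).
\]

\smallskip\noindent
(4) \emph{Lifting on the links.} A solution of the link family over $H$ is the same thing as a solution $g_2$ of the original family on $\{(k,\tau,x)\in h^*X:(k,|x|)\in M^+\}$ such that
\begin{equation}\label{eq:outer}
|g_2(k,\tau,x)-y'(k,\tau)|\leq\ep(k,|x|).
\end{equation}
Since $\ep>u_2$, the mapping $g_0$ gives a solution of the link family over $M^+\times\{0\}$. By \eqref{eq:inner} and $\ep>u_3$, the mapping $g_1$ gives one over $O\times I$, where $O:=\{(k,r)\in M^+:r<\rho(k)\}$. They agree over $O\times\{0\}$. The set $C:=\{(k,r)\in M^+:r\leq\rho(k)/2\}$ is closed in $M^+$ and contained in $O$. By Lemma \ref{lem:relative}, there is a solution $g_2$ over $H$ which equals $g_0$ for $\tau=0$, and equals $g_1$ for $|x|\leq\rho(k)/2$.

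Let $U':=\{k:(k,0)\in M'\}$, an open neighbourhood of $K_0$. For $k\in U'$, set $g_2(k,\tau,0):=y(k,\tau)$. The extended mapping is continuous at $(k,\tau,0)$ when $k\in U'\cap K_1$, because it coincides with $g_1$ nearby. It is continuous there when $k\in K_0$, by \eqref{eq:outer}, because $\ep(k,0)=0$ and $y'(k,\tau)=y(k,\tau)$.

Thus $g_2$ is a germ over $U'\times I$ that extends $g_0$ and agrees with $g_1$ over $(U'\cap K_1)\times I$. Since $K=U'\cup K_1$, the two germs glue. This proves Claim \ref{claim:germ} and the proposition.
\end{proof}

\section{Relative statements and homotopy classes}\label{sec:rel}

Because Theorem \ref{thm:main} places no restriction on $Z$, it implies its own relative version.

\begin{corollary}\label{cor:rel}
Let $f$ be a solution of \eqref{eq:system} which is semialgebraic on a semialgebraic subset $Y\subset X$. Let $C\subset X$ be compact, and let $\ep>0$. Then $f$ has a straightening $F$ such that $F(x,\tau)=f(x)$ on $Y\times I$, and $|F(x,\tau)-f(x)|<\ep$ on $C\times I$.
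\end{corollary}

\begin{proof}
Cover $C$ by finitely many open cubes $B_j$, with centres $a_j\in C$, such that $f(X\cap B_j)\subset B(f(a_j),\ep/2)$. Add to \eqref{eq:system} the conditions that $y\in B(f(a_j),\ep/2)$ for $x\in B_j$, and that $y=f(x)$ for $x\in Y$. The new system is semialgebraic, and $f$ solves it. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ec}]
Suppose that $f\in\cC(X)^D$ satisfies the conditions. For each $j$, choose a point of $X$ at which the function $q_j(f)$ is nonzero, and let $Y$ be the finite set of these points. Apply Corollary \ref{cor:rel} to the system $p_i(x,y)=0$.
\end{proof}

The following extends the comparison theorem of \cite{DK} from products to arbitrary semialgebraic projections $Z\to X$. Homotopies are understood to pass through solutions.

\begin{corollary}
The natural mapping from semialgebraic homotopy classes of semialgebraic solutions of \eqref{eq:system} to homotopy classes of all solutions is a bijection.
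\end{corollary}

\begin{proof}
Surjectivity is Theorem \ref{thm:main}. A homotopy between two semialgebraic solutions is a solution of a system on $X\times I$ which is semialgebraic on $X\times\{0,1\}$. So injectivity follows from Corollary \ref{cor:rel}.
\end{proof}

\section{Nonlinear $\cC^m$ solutions on curves}\label{sec:curve}

We will use the theorem of Kurdyka and Paw{\l}ucki \cite{KP}: a semialgebraic Whitney field of order $m$ on a closed subset of $\R^n$ is the Taylor field of a semialgebraic $\cC^m$ function on $\R^n$. The next lemma is due to Bierstone and Campesato. It is the part of the proof of \cite[Proposition 2.3]{BC} in which the equations play no role, and we include a short argument.

Write points of $\R^n$ as $(s,z)\in\R\times\R^{n-1}$. A \emph{cluster} is a union of graphs of continuous semialgebraic mappings $\psi_1,\dots,\psi_q:[0,\delta)\to\R^{n-1}$, with distinct values for $s>0$, such that $\psi_i(s)=o(s)$. Put $\rho_{ij}:=|\psi_i-\psi_j|$. All estimates are as $s\to0+$.

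\begin{lemma}[\cite{BC}]\label{lem:BC}
Let $c_{i,\beta}:(0,\delta)\to\R^D$ be semialgebraic, for $1\leq i\leq q$ and $\beta\in\mathbb N^{n-1}$ of order $|\beta|\leq m$. Suppose that, for all $\beta$, $i$ and $j\neq i$,
\begin{equation}\label{eq:cluster}
c_{i,\beta}=o(s^{m-|\beta|}),\qquad
c_{i,\beta}-\sum_{|\gamma|\leq m-|\beta|}c_{j,\beta+\gamma}\frac{(\psi_i-\psi_j)^\gamma}{\gamma!}=o(\rho_{ij}^{m-|\beta|}).
\end{equation}
Then, near $0$, the cluster carries a semialgebraic Whitney field of order $m$ which vanishes at $0$, and whose constant term at $(s,\psi_i(s))$ is $c_{i,0}(s)$.
\end{lemma}

\begin{proof}
If $\eta$ and $u>0$ are semialgebraic, $u=O(s)$ and $\lambda\in\mathbb Z$, then, by Puiseux expansion or \cite[Lemma 5.1]{BC},
\begin{equation}\label{eq:deriv}
\eta=o(u^\lambda)\quad\Longrightarrow\quad\eta^{(k)}=o(u^{\lambda-k}),\quad k\geq1.
\end{equation}
In particular, $\psi_i^{(k)}=o(s^{1-k})$. Put $p_i(s,z):=\sum_\beta c_{i,\beta}(s)(z-\psi_i(s))^\beta/\beta!$, and let $\gamma\in\mathbb N^n$, $|\gamma|\leq m$. By \eqref{eq:deriv} with $u=s$ and Leibniz's rule, $\partial^\gamma p_i=o(s^{m-|\gamma|})$ on the convex set $\{|z|\leq s\}$. So the Taylor field of $p_i$, extended by zero at the origin, is a Whitney field on this set near $0$.

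By \eqref{eq:cluster}, $p_i-p_j=\sum_\beta e_\beta(s)(z-\psi_i(s))^\beta/\beta!$ with $e_\beta=o(\rho_{ij}^{m-|\beta|})$. Also $\psi_i^{(k)}=O(\rho_{ij}^{1-k})$ for $k\geq1$. By \eqref{eq:deriv} with $u=\rho_{ij}$ and Leibniz's rule,
\[
\partial^\gamma(p_i-p_j)(s,\psi_i(s))=o(\rho_{ij}^{m-|\gamma|}).
\]
Since $\psi_j$ is Lipschitz near $0$, $\rho_{ij}(s)$ is at most a constant times the distance from $(s,\psi_i(s))$ to the graph of $\psi_j$. Hence the field given by $p_i$ on the $i$th graph satisfies Whitney's conditions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
We may assume that $X$ is closed, by imposing no condition on $\overline X\setminus X$. By $\cC^m$ cell decomposition, there is a finite set $\Sigma\subset X$ such that each connected component $\Gamma$ of $X\setminus\Sigma$ is a $\cC^m$ graph over an open interval of a coordinate axis, and $Z|_\Gamma$ is a finite disjoint union of cells $C$, each with a semialgebraic $\cC^m$ diffeomorphism $C\to\Gamma\times(0,1)^k$ over $\Gamma$. Every such cell contains the graph of a semialgebraic $\cC^m$ solution on $\Gamma$. Two such solutions whose graphs lie in the same cell over a subarc can be \emph{spliced} there, using a semialgebraic $\cC^m$ cutoff function and the convexity of $(0,1)^k$.

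Call $x\in X\setminus\Sigma$ \emph{regular} if the graph of $f|_X$ lies in a single cell $C(x)$ near $x$. Finitely many locally closed sets $\{x:(x,f(x))\in C\}$ cover each arc, so the regular points are open and dense in it.

\smallskip\noindent
(1) \emph{Local solutions.} Let $a\in X$. Group the half-branches of $X$ at $a$ by their tangent half-lines. In suitable affine coordinates, each group is a cluster. Call an assignment of cells $C_i$ to the branches of a cluster \emph{admissible} if there is a sequence $s_\nu\to0+$ such that, for all $i$ and $\nu$, the point $(s_\nu,\psi_i(s_\nu))$ is regular with cell $C_i$. Admissible assignments exist, since the regular points are open and dense and there are only finitely many cells.

We claim that, given an admissible assignment for each cluster, there is a semialgebraic $\cC^m$ mapping near $a$ in $\R^n$, equal to $f(a)$ at $a$, whose graph over each punctured branch lies in the assigned cell. Subtracting a polynomial from the variable $y$, we may assume that $f$ is $m$-flat at $a$. Fix a cluster, and let $E_s$ be the set of vectors $c=(c_{i,\beta})$ such that $(s,\psi_i(s),c_{i,0})\in C_i$ for all $i$. The conditions \eqref{eq:cluster} can be written $R(s)c(s)\to0$, where $R$ is a semialgebraic matrix.

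By Taylor's theorem, the functions $\partial_z^\beta f(s,\psi_i(s))$ satisfy \eqref{eq:cluster}, and they give a point of $E_s$ when $s=s_\nu$. So the semialgebraic function $\mu(s):=\inf\{|R(s)c|:c\in E_s\}$ is finite and tends to $0$ along the sequence $s_\nu$, and hence as $s\to0+$. Choose $c(s)\in E_s$ semialgebraically with $|R(s)c(s)|<\mu(s)+s$. Lemma \ref{lem:BC} gives a Whitney field on the cluster that vanishes at $a$. For points $p,p'$ of different clusters, $|p-p'|$ is comparable to $|p-a|+|p'-a|$. The fields therefore form a Whitney field on a compact neighbourhood of $a$ in $X$, and the claim follows from \cite{KP}.

\smallskip\noindent
(2) \emph{Joining regular points.} Identify an arc $\Gamma$ with an interval. For regular points $x\leq x'$, write $x\sim x'$ if there is a semialgebraic $\cC^m$ solution on a neighbourhood of $[x,x']$ whose graph lies in $C(x)$ near $x$ and in $C(x')$ near $x'$. This relation is reflexive, and it is transitive by splicing.

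Every $a\in\Gamma$ has a neighbourhood $U_a$ such that $x\sim x'$ for all regular $x\leq a\leq x'$ in $U_a$. This is clear if $a$ is regular. Otherwise, the two sides of $a$ are separate clusters, each with one branch. If $U_a$ is small, every cell $C(x)$ with $x\in U_a$ is admissible for the side containing $x$. We apply (1) to each of the finitely many admissible pairs, and shrink $U_a$ again.

It follows that $x\sim x'$ for all regular $x\leq x'$. If not, fix $x$ and let $a$ be the infimum of the regular $x'\geq x$ for which this fails. There is a regular $x''\in U_a\cap[x,a]$ with $x\sim x''$. Then $x\sim x'$ for all regular $x'\geq a$ in $U_a$, which is a contradiction.

\smallskip\noindent
(3) \emph{The global solution.} Use (1) at each point of $\Sigma$. Near each end of an arc $\Gamma$ at a point of $\Sigma$, choose a regular point whose cell is the one assigned to that branch. At an unbounded end, choose any regular point sufficiently far out, and a solution lying in its cell. Join the two chosen points of $\Gamma$ by (2), and splice.

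We obtain a semialgebraic solution on $X$. It extends to a semialgebraic $\cC^m$ mapping near each point of $\Sigma$, by (1). It also extends to a semialgebraic neighbourhood of each $\Gamma$ meeting $X$ only in $\Gamma$, by composition with a coordinate projection. These finitely many neighbourhoods and $\R^n\setminus X$ cover $\R^n$. A semialgebraic $\cC^m$ partition of unity combines the extensions without changing their values on $X$.
\end{proof}

\section{O-minimal generalization}\label{sec:omin}

Let an o-minimal expansion of the real field be given, and read ``definable'' for ``semialgebraic'' throughout. Sections \ref{sec:main}--\ref{sec:rel} use only closure under first-order definitions, monotonicity, cell decomposition, the dimension of fibres, triangulation and trivialization. All are available in this setting \cite[Chapters 3, 4, 8, 9]{vdD}. No growth estimate enters, so the structure need not be polynomially bounded. In Section \ref{sec:curve}, we use in addition definable choice and $\cC^m$ cell decomposition \cite[Chapters 6, 7]{vdD}, the extension theorem \cite{KP} (which also supplies $\cC^m$ cutoff functions), and the estimate \eqref{eq:deriv}, which is proved for definable functions in \cite[Lemma 5.1]{BC}.

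All our theorems and corollaries therefore hold in the definable setting. In particular, the additional hypotheses in the theorems of \cite{ST} can be removed.

\begin{theorem}
Let $\Phi$ be a set-valued mapping from a subset of $\R^n$ to $\R^D$ whose graph is definable in an o-minimal expansion of the real field. If $\Phi$ has a continuous selection, then it has a continuous selection definable in the same structure.
\end{theorem}

\begin{thebibliography}{vdD}

\bibitem[A]{A} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[AT]{AT} M. Aschenbrenner and A. Thamrongthanyalak, \emph{Whitney's extension problem in o-minimal structures}, Rev. Mat. Iberoam. \textbf{35} (2019), 1027--1052.

\bibitem[BO]{BO} E. Baro and M. Otero, \emph{On o-minimal homotopy groups}, Q. J. Math. \textbf{61} (2010), 275--289.

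\bibitem[BC]{BC} E. Bierstone and J.-B. Campesato, \emph{$\cC^m$ solutions of semialgebraic equations on curves}, arXiv:2610.07210 (2026).

\bibitem[CP]{CP} M. Czapla and W. Paw{\l}ucki, \emph{Michael's theorem for Lipschitz cells in o-minimal structures}, Ann. Polon. Math. \textbf{117} (2016), 101--107.

\bibitem[DK]{DK} H. Delfs and M. Knebusch, \emph{Locally semialgebraic spaces}, Lecture Notes in Math. 1173, Springer, 1985.

\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge Univ. Press, 1998.

\bibitem[FK]{FK} C. Fefferman and J. Koll\'ar, \emph{Continuous solutions of linear equations}, in: From Fourier analysis and number theory to Radon transforms and geometry, Dev. Math. 28, Springer, 2013, 233--282.

\bibitem[FL]{FL} C. Fefferman and G. K. Luli, \emph{$C^m$ semialgebraic sections over the plane}, J. Math. Soc. Japan \textbf{74} (2022); arXiv:2101.06334.

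\bibitem[G]{G} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[H]{H} R. Hardt, \emph{Semi-algebraic local-triviality in semi-algebraic mappings}, Amer. J. Math. \textbf{102} (1980), 291--302.

\bibitem[JL]{JL} F. Jiang and G. K. Luli, \emph{Semialgebraic $C^m$ solutions to a univariate system of linear inequalities with Nash forcing}, arXiv:2610.22772 (2026).

\bibitem[KP]{KP} K. Kurdyka and W. Paw{\l}ucki, \emph{O-minimal version of Whitney's extension theorem}, Studia Math. \textbf{224} (2014), 81--96.

\bibitem[M]{M} J. Milnor, \emph{Two complexes which are homeomorphic but combinatorially distinct}, Ann. of Math. \textbf{74} (1961), 575--590.

\bibitem[SY]{SY} M. Shiota and M. Yokoi, \emph{Triangulations of subanalytic sets and locally subanalytic manifolds}, Trans. Amer. Math. Soc. \textbf{286} (1984), 727--750.

\bibitem[ST]{ST} S. Sokantika and A. Thamrongthanyalak, \emph{Definable continuous selections of set-valued maps in o-minimal expansions of the real field}, Bull. Polish Acad. Sci. Math. \textbf{65} (2017), 97--105.

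\bibitem[T]{T} R. Thom, \emph{La stabilit\'e topologique des applications polynomiales}, Enseign. Math. \textbf{8} (1962), 24--33.

\end{thebibliography}
\end{document}
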